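\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\e{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title{Stability of Multi-dimensional Shock Formation\\ at the Regularity of Local Well-posedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study rough perturbations of shock-forming solutions of the compressible Euler equations in two and three dimensions. The unperturbed flow may have any amplitude and needs no symmetry, and its first singularities are assumed to be non-degenerate. We prove that blow-up persists under all perturbations which are small in $H^s$, for every $s>n/2+1$, and that the lifespan is H\"older continuous at the unperturbed data. Vorticity and variable entropy are allowed. For irrotational isentropic flows, continuity of the lifespan is obtained for $s>2$ in three dimensions and for $s>7/4$ in two dimensions. It fails for all smaller exponents.
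\end{abstract}

\section{Introduction}

This paper deals with the amount of regularity that is needed for the stability of shock formation in a compressible gas. We show that, in dimensions $n=2,3$, the breakdown of a shock-forming flow and the time at which it occurs are stable in the Sobolev spaces of the local existence theory.

In one dimension the blow-up theory goes back to Lax \cite{Lax64} and John \cite{John}, and it needs only one or two derivatives of the data. In several dimensions, Sideris \cite{Si} proved breakdown by integrating the conservation laws against a test function and using the sign of the nonlinear flux (see \cite{Si2} for weak solutions). His argument works for $C^1$ solutions, but it asks for a constant state ahead of the wave and does not identify the blow-up time. The constructive theory without symmetry was created by Alinhac \cite{Al} and Christodoulou \cite{Ch,ChMiao}. It now includes the stability of simple plane waves, due to Speck--Holzegel--Luk--Wong \cite{SHLW} and Luk--Speck \cite{LS1,LS2}, and the point shocks of Buckmaster--Shkoller--Vicol \cite{BSV}. The maximal development was studied by Abbrescia--Speck \cite{AS1,AS2} and Shkoller--Vicol \cite{SV}, and general small irrotational data were treated by Klainerman--Wang--Yang--Yu \cite{KWYY}.

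As is pointed out in \cite[Section 1.2]{AS1}, the constructive methods need data in Sobolev spaces of high order, because their top-order energies may be singular at the shock. The lowest order known to us is $H^7$, in \cite{SV}. In contrast, the Cauchy problem is well posed in $H^s$ for $s>n/2+1$ (cf.\ \cite{Kato,Majda}). For irrotational isentropic flows, Smith--Tataru \cite{ST} lowered this to $s>2$ if $n=3$ and $s>7/4$ if $n=2$; see \cite{DLMS,Wang} for extensions with vorticity. The rough blow-up examples of Lindblad \cite{Li} are exactly planar where the singularity forms, so they give no stability statement.

This leaves the following question: \emph{does a shock-forming flow still break down, at nearly the same time, if the perturbation is small only in a norm of the local existence theory?} Continuous dependence shows that the perturbed solution becomes very steep. It does not exclude that rough transversal waves then disperse the steep front, so that the solution stays classical. We show that this cannot happen at a non-degenerate shock, for all $s>n/2+1$ and, for irrotational isentropic flows, in the whole range of \cite{ST}. We estimate the perturbed solution only ahead of the incipient shock, and use only conservation laws behind it. For the same reason we obtain the blow-up and its time, but not the shape of the rough solution at that time.

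\section{Shock Formation and Main Results}

Let $n\in\{2,3\}$ and $\Omega=\R^{n'}\times\T^{n-n'}$ with $0\le n'\le n$. A polytropic gas in $\Omega$ is governed by
\begin{equation}\label{Euler}
\left\{
\begin{aligned}
&\rho_t+\dv(\rho u)=0,\\
&(\rho u)_t+\dv(\rho u\otimes u)+\nabla p=0,\\
&S_t+u\cdot\nabla S=0,
\end{aligned}\right.
\qquad p=\frac1\gamma\rho^\gamma e^S,\quad\gamma>1,
\end{equation}
where $\rho$, $u$, $S$ are the density, velocity and entropy. The sound speed is $c=\sqrt{\gamma p/\rho}$. Put
\[
h=e^{S/(2\gamma)},\qquad \varpi=\rho h^2,\qquad U=(\rho,\rho u,\rho h)\in\cO:=(0,\infty)\times\R^n\times(0,\infty),
\]
so that $p=\varpi^\gamma/\gamma$. For $C^1$ solutions the last equation of \eqref{Euler} can be replaced by $(\rho h)_t+\dv(\rho hu)=0$. We write the resulting system as
\begin{equation}\label{sys}
\cP U:=\partial_tU+\sum_{j=1}^n\partial_jf_j(U)=0,\qquad A_j=f_j'.
\end{equation}

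Fix a constant state $U_\infty\in\cO$. For $\cO$-valued data $U_0\in U_\infty+H^s(\Omega)$ with $s>n/2+1$, let $T(U_0)$ be the lifespan of the $H^s$ solution. It does not depend on $s$. If it is finite, then the gradient becomes unbounded or the solution leaves every compact subset of $\cO$ (cf.\ \cite{Majda}).

Let $\bar U$ be a solution on $[0,T)\times\Omega$ whose data $\bar U_0\in U_\infty+H^3$ equal $U_\infty$ outside a compact set.

\begin{defn}\label{def}
A point $x_*\in\Omega$ is \emph{regular} if $\bar U$ has an $\cO$-valued $C^2$ extension to a neighbourhood of $(T,x_*)$. It is a \emph{pre-shock point} if there are Euclidean coordinates $x=(x_1,y)$ centred at $x_*$, and $C^{22}$ functions $X(t,\xi,y)\in\R$ and $W(t,\xi,y)\in\cO$ defined near $P_*=(T,0,0)$, such that
\[
\bar U\big(t,X(t,\xi,y),y\big)=W(t,\xi,y),\qquad \mu:=X_\xi>0\qquad\text{for }t<T,
\]
and such that at $P_*$
\begin{equation}\label{preshock}
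X=0,\quad\nabla_yX=0,\quad X_t=(u_1+c)(W),\quad W_\xi\ne0,\quad \mu=0,\quad\mu_t<0,\quad\mu_{\xi\xi}>0 .
\end{equation}
We say that $\bar U$ \emph{forms a non-degenerate shock at time $T$} if each point of $\Omega$ is regular or a pre-shock point, and there is at least one pre-shock point.
\end{defn}

This is the geometric blow-up of \cite{Al,Ch}. The function $\mu$ plays the role of the inverse foliation density, and $\mu_{\xi\xi}>0$ is the transversal convexity of \cite{AS1}. No convexity in $y$ is assumed. The smoothness in Definition \ref{def} is required of the unperturbed flow only.

\begin{thm}\label{thm1}
Assume that $\bar U$ forms a non-degenerate shock at time $T$, and let $n/2+1<s\le3$. There is $M>0$ with the following property. For every $R>0$ there is $\e_0>0$ such that all data with
\[
\|U_0-\bar U_0\|_{H^s}\le R,\qquad \|U_0-\bar U_0\|_{L^2}\le\e_0
\]
have finite lifespan, and
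\begin{equation}\label{lifespan}
|T(U_0)-T|\le\|U_0-\bar U_0\|_{L^2}^{1/M}.
\end{equation}
In particular, all data in a neighbourhood of $\bar U_0$ in $H^s$ lead to blow-up.
\end{thm}

\begin{rem}
Simple plane waves on $\T^n$ or $\R\times\T^{n-1}$ are explicit examples, of any amplitude. For these, $u=u_1e_1$, both $S$ and $u_1-2c/(\gamma-1)$ are constant, and $u_1+c=w_0(\xi)$ on the plane $x_1=\xi+tw_0(\xi)$. Let $w_0$ be smooth and non-constant, and either periodic or equal to one constant outside a compact set. Then Definition \ref{def} holds with $T=-1/\min w_0'$, provided that $w_0'''>0$ wherever the minimum is attained.
\end{rem}

Next we consider \emph{potential data}, by which we mean data with $\operatorname{curl}u=0$ and with $S$ equal to the entropy of $U_\infty$. Set
\[
s_n=\frac{n+5}4,\qquad\text{so that } s_2=\frac74,\quad s_3=2 .
\]

\begin{thm}\label{thm2}
Assume that $\bar U$ has potential data and forms a non-degenerate shock at time $T$.
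\begin{enumerate}
\item[(i)] Let $s_n<s\le3$, and let $U_0^k\in U_\infty+H^3$ be potential data such that $U_0^k-\bar U_0$ is bounded in $H^s$ and tends to zero in $L^2$. Then $T(U_0^k)\to T$.
\item[(ii)] If $0\le s<s_n$, there are potential data $U_0^k\in U_\infty+H^3$ such that $U_0^k-\bar U_0\to0$ in $H^s$ and $T(U_0^k)\to0$.
\end{enumerate}
\end{thm}

\begin{rem}
In (i) the $H^3$ norms are not assumed to be bounded. For $s\le n/2+1$, even the gradients of the data may tend to infinity in $L^\infty$. Part (ii) adapts the construction of \cite{Li}. We do not treat the endpoint $s=s_n$.
\end{rem}

Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec3} and \ref{sec4}, respectively.

\section{Proof of Theorem \ref{thm1}: Flows with Vorticity and Entropy}\label{sec3}

Let $\tau>0$ be small, and put $t_0=T-\tau$ and $t_1=T+\tau$. We first continue $\bar U$ to time $t_1$ as an approximate solution, by stopping the steepening in a thin layer. Ahead of this layer the perturbed solution $U$ is then known up to time $t_1$. If $U$ is still classical at that time, its energy relative to the approximate solution is $O(\tau^{5/2})$. On the other hand, a suitable combination of the conservation laws shows that this energy is at least of order $\tau^{9/4}$, which is a contradiction. Constants $C,c_0$ are independent of $\tau$ and of $U$.

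The energy $\eta=\frac12\rho|u|^2+p/(\gamma-1)$ is a convex entropy for \eqref{sys}. For a function $q$ on $\cO$, write $q(U|V)=q(U)-q(V)-q'(V)(U-V)$. If the quantities attached to $V$ carry a tilde, then
\[
\begin{aligned}
\eta(U|V)&=\tfrac12\rho|u-\tilde u|^2+\tfrac1{\gamma-1}\,p(U|V),\\
p(U|V)&=\tfrac1\gamma(\varpi^\gamma-\tilde\varpi^\gamma)-\tilde\varpi^{\gamma-1}(\varpi-\tilde\varpi)+\tilde\varpi^{\gamma-1}\rho(h-\tilde h)^2,\\
f_j(U|V)&=\big(0,\ \rho(u_j-\tilde u_j)(u-\tilde u)+p(U|V)e_j,\ \rho(u_j-\tilde u_j)(h-\tilde h)\big).
\end{aligned}
\]
Thus $\eta''>0$, and $\eta''$ symmetrizes \eqref{sys}. For $V$ in a compact subset of $\cO$ and for \emph{all} $U\in\cO$, we have
\begin{equation}\label{rel}
\begin{gathered}
|f(U|V)|\le C\eta(U|V),\qquad |U-V|\le C\big(\eta(U|V)^{1/2}+\eta(U|V)\big),\\
|U|+|f(U)|\le C\big(1+\eta(U|V)\big).
\end{gathered}
\end{equation}
The first bound is read off from the formulas, the second follows from the convexity of $\eta$, and the third follows from the other two.

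We begin with two standard lemmas. The first is used both on $\Omega$ and on $\R^n$, with any constant state as $U_\infty$.

\begin{lem}\label{pert}
Let $0<\theta<1$ and $(1-\theta)s>n/2+1$. Let $V\in C([t',t''];U_\infty+H^s)$ be a $C^1$ function with values in a compact set $\mathcal K\subset\cO$. Let $G\in C([t',t''];H^s)$ and $Z_0\in U_\infty+H^s$. Put
\[
\begin{gathered}
\Lambda=\exp\int_{t'}^{t''}\big(1+\|\nabla V\|_{L^\infty}+\|G\|_{L^\infty}\big)dt,\qquad
D=\|Z_0-V(t')\|_{L^2}+\|G-\cP V\|_{L^1L^2},\\
B=\|V-U_\infty\|_{L^\infty H^s}+\|Z_0-U_\infty\|_{H^s}+\|G\|_{L^1H^s}.
\end{gathered}
\]
There is $C=C(s,\theta,\mathcal K,U_\infty)$ such that, if $\Lambda^CD^\theta B^{1-\theta}\le1/C$, then the solution of $\cP Z=G$, $Z(t')=Z_0$ exists on $[t',t'']$ and satisfies
\[
\|Z-V\|_{L^2}\le C\Lambda^CD,\quad \|Z-V\|_{H^s}\le C\Lambda^CB,\quad \|Z-V\|_{W^{1,\infty}}\le C\Lambda^CD^\theta B^{1-\theta}.
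\]
\end{lem}

\begin{proof}
Consider the solution as long as $\|Z-V\|_{W^{1,\infty}}\le\frac12\min\{1,\operatorname{dist}(\mathcal K,\partial\cO)\}$. The first derivatives of the symmetrizer $\eta''(Z)$ are then bounded by $C(1+|\nabla V|+|G|)$. The $L^2$ estimate for
\[
\Big(\partial_t+\sum A_j(Z)\partial_j\Big)(Z-V)=G-\cP V-\sum\big(A_j(Z)-A_j(V)\big)\partial_jV
\]
gives the first bound. With $J=(1-\Delta)^{1/2}$, the Kato--Ponce inequality \cite{KP} and Moser's inequality give
\begin{equation}\label{KP}
\|[J^s,A_j(Z)]\partial_jZ\|_{L^2}\le C\|\nabla Z\|_{L^\infty}\|Z-U_\infty\|_{H^s}\qquad(s>0).
\end{equation}
So the $L^2$ estimate for $J^s(Z-U_\infty)$ gives the second bound. The third follows by interpolation and the embedding $H^{(1-\theta)s}\subset W^{1,\infty}$. It improves the initial assumption, and the solution continues to $t''$.
\end{proof}

\begin{lem}\label{uniq}
Let $K=\{t'\le t\le t'',\ \varphi_1\ge0,\ \varphi_2\ge0\}$ be a compact region with piecewise $C^1$ boundary. Let $U$ and $Z$ be $C^1$ solutions of \eqref{sys} on $K$ which agree at $t=t'$. Suppose that the velocity and the sound speed of $Z$ satisfy
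\begin{equation}\label{space}
\partial_t\varphi_i+u\cdot\nabla\varphi_i+c|\nabla\varphi_i|<0\qquad\text{on }K\cap\{\varphi_i=0\},\quad i=1,2.
\end{equation}
Then $U=Z$ on $K$.
\end{lem}

\begin{proof}
Since $U$ is $C^1$, we have $(\partial_t+\sum A_j(Z)\partial_j)(U-Z)=O(|U-Z|)$. Multiply by $\eta''(Z)(U-Z)$ and integrate. The lateral boundary terms have a good sign by \eqref{space}, and Gronwall's inequality gives the result.
\end{proof}

Now let $x_*$ be any pre-shock point. Since $\mu\ge0$ at $t=T$, we have $\mu_\xi=0$ and $\nabla_y\mu=0$ at $P_*$. Let $\xi_0(y)$ be the solution of $\mu_\xi(T,\xi_0(y),y)=0$ with $\xi_0(0)=0$. We shift $\xi$ by $\xi_0(y)$ and then multiply it by a positive constant. In this way \eqref{preshock} is kept, $X$ and $W$ are of class $C^{20}$, and
\[
\mu_\xi(T,0,y)=0,\qquad \mu_t(P_*)=-1 .
\]
Define
\[
b=\tfrac12\mu_{\xi\xi}(P_*),\qquad a=\sqrt{\tau/b},\qquad \hat t=\frac{t-T}\tau,\qquad\hat\xi=\frac\xi a .
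\]
In a small fixed box around $P_*$ we have $|\mu_t+1|\le0.01$ and $\mu(T,\xi,y)\ge0.99\,b\xi^2$. Hence
\begin{equation}\label{mulow}
\mu/\tau\ge0.99\,\hat\xi^2-\hat t-0.01\qquad\text{for }|\hat t|\le1 .
\end{equation}
We also have $\mu\ge0.99(T-t)$ for $t<T$, and the image of the box contains all points near $(T,x_*)$ with $t<T$. By Lemma \ref{uniq}, $\bar U=U_\infty$ outside a fixed compact subset of $\Omega$. So a covering argument shows that $\bar U$ stays in a compact subset of $\cO$ and that
\begin{equation}\label{typeI}
\|\nabla\bar U(t)\|_{L^\infty}\le\frac C{T-t},\qquad \|\bar U(t)-U_\infty\|_{H^3}\le\frac C{(T-t)^C}.
\end{equation}
The second bound follows from the first and \eqref{KP}. Finally, the equation $\cP\bar U=0$ says that the $C^{19}$ function
\[
\cR:=\mu\Big(W_t+\sum_{j\ge2}A_j(W)\partial_jW\Big)+\Big(A_1(W)-X_t-\sum_{j\ge2}\partial_jX\,A_j(W)\Big)W_\xi
\]
vanishes for $t\le T$. Therefore $|\cR|\le C\tau^{19}$ for $t\le t_1$.

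\begin{lem}\label{approx}
Let $x_*\in\Omega$. There is $\delta>0$ such that, for all small $\tau$, there is a $C^1$ function $V$ on $[t_0,t_1]\times\{|x-x_*|\le2\delta\}$, with values in a fixed compact subset of $\cO$, which satisfies
\begin{equation}\label{Vest}
V(t_0)=\bar U(t_0),\qquad |\nabla V|+|\cP V|\le C/\tau,\qquad\|\cP V(t)\|_{L^2}\le C\tau^{1/4}.
\end{equation}
\end{lem}

\begin{proof}
At a regular point we take the $C^2$ extension of $\bar U$, for which $\cP V=O(\tau)$.

Let $x_*$ be a pre-shock point. Choose a smooth function $0\le\omega\le1$ with $\omega(\hat t)=0$ for $\hat t\le-3/4$ and $\omega(\hat t)=1$ for $\hat t\ge-1/2$. Choose $\zeta\in C_0^\infty(-20,6/5)$ such that $\zeta'\ge2$ on $[-1.1,1.1]$, $\zeta'\ge0$ on $[-10,\infty)$, and $\zeta'\ge-1$ everywhere. Set
\[
\tilde X=X+a\tau\,\omega(\hat t)\zeta(\hat\xi),\qquad\tilde\mu=\tilde X_\xi=\mu+\tau\omega\zeta'.
\]
By \eqref{mulow}, $\tilde\mu/\tau$ is at least $0.49$ for $|\hat\xi|\le1.1$, and at least $0.18$ elsewhere. So we can define $V$ by
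\[
V\big(t,\tilde X(t,\xi,y),y\big)=W(t,\xi,y).
\]
Its domain contains a fixed ball $|x|\le2\delta$, because $X(T,\cdot,0)$ is strictly increasing. The chain rule gives $|\nabla V|\le C/\tau$ and
\begin{equation}\label{res}
\cP V=\frac{\cR+\mathcal G}{\tilde\mu},\qquad
\mathcal G=\tau\omega\zeta'\Big(W_t+\sum_{j\ge2}A_j(W)\partial_jW\Big)-a\,\omega'\zeta\,W_\xi .
\end{equation}
Here $|\mathcal G|\le Ca$, and $\mathcal G$ is supported in $-20<\hat\xi<6/5$. Hence $|\cP V|\le Ca/\tau$. Since $dx=\tilde\mu\,d\xi dy$, we also get $\|\cP V\|_{L^2}^2\le Ca^3/\tau\le C\tau^{1/2}$.
\end{proof}

The upper bound for the energy comes from the relative entropy method of Dafermos \cite{Da} and DiPerna \cite{Di}.

\begin{lem}\label{upper}
For small $\tau$ there is a function $\widehat U$ on $[t_0,t_1]\times\Omega$, with values in a fixed compact subset of $\cO$, which has the following property. If $U$ is an $H^s$ solution on $[t_0,t_1]$ with $s>n/2+1$, and $\|(U-\bar U)(t_0)\|_{L^2\cap L^\infty}\le\tau^2$, then
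\[
\sup_{t_0\le t\le t_1}\int_\Omega\eta(U|\widehat U)\,dx\le C\tau^{5/2}.
\]
\end{lem}

\begin{proof}
Cover $\Omega$ by finitely many balls from Lemma \ref{approx}, with functions $V_i$, and by an exterior region in which we take $V_0=U_\infty$. Let $\chi_i(x)$ be a subordinate partition of unity, independent of $\tau$, and put $\widehat U=\sum\chi_iV_i$. The $V_i$ agree at time $t_0$. So \eqref{Vest} and the $L^2$ estimate on truncated cones of height $2\tau$ give
\[
\|V_i-V_l\|_{L^2(\operatorname{supp}\chi_i\cap\operatorname{supp}\chi_l)}\le C\tau^{5/4}.
\]
Moreover,
\[
\cP\widehat U=\sum_i\chi_i\cP V_i+\sum_{i,j}\chi_i\big(A_j(\widehat U)-A_j(V_i)\big)\partial_jV_i+\sum_{i,j}\partial_j\chi_i\,A_j(\widehat U)(V_i-\widehat U).
\]
Hence $\widehat U$ satisfies \eqref{Vest} on all of $\Omega$. The quantity $E(t)=\int\eta(U|\widehat U)dx$ obeys
\[
E'(t)=-\sum_j\int\eta''(\widehat U)\big(\partial_j\widehat U,f_j(U|\widehat U)\big)dx-\int\eta''(\widehat U)\big(\cP\widehat U,U-\widehat U\big)dx .
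\]
By \eqref{rel} and \eqref{Vest},
\[
E'\le C\tau^{-1}E+C\tau\|\cP\widehat U\|_{L^2}^2\le C\tau^{-1}E+C\tau^{3/2}.
\]
Since $E(t_0)\le C\tau^4$, the lemma follows from Gronwall's inequality.
\end{proof}

From now on we fix one pre-shock point $x_*=0$, and $V$ denotes the function built there in Lemma \ref{approx}. By a Galilean transformation and a change of the units of time and density, we may assume that the state $U_*=W(P_*)$ has $\rho=h=c=1$ and $u=0$. These transformations act linearly on $U$ and preserve Definition \ref{def}.

At $P_*$, the identity $\cR=0$ says that $W_\xi$ is an eigenvector of $A_1(U_*)$ for the simple eigenvalue $u_1+c=1$. Applying the corresponding left eigenvector to $\partial_\xi\cR(P_*)=0$, we find that the derivative of $u_1+c$ in the direction $W_\xi$ equals $\mu_t=-1$. Therefore
\[
W_\xi(P_*)=-r,\qquad r:=\frac2{\gamma+1}(1,e_1,1).
\]
We introduce a transversal length and a scaled normal coordinate,
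\[
d=a^{5/4},\qquad z=\frac{x_1-X(t,0,y)}{a\tau}.
\]
For $|\hat t|\le1$, $|y|\le5d$ and bounded $\hat\xi$, Taylor's formula at $P_*$ gives, as $a\to0$,
\begin{equation}\label{Taylor}
\begin{gathered}
W=U_*-a\hat\xi r+O(d),\qquad X_t=1-a\hat\xi+O(d),\qquad\nabla_yX=O(d),\\
\mu/\tau=\hat\xi^2-\hat t+o(1),\qquad z\big|_{x_1=X(t,\xi,y)}=\tfrac13\hat\xi^3-\hat t\hat\xi+o(1).
\end{gathered}
\end{equation}
The regions ahead of the shock are defined, for $0\le\alpha\le1$, by
\[
\begin{gathered}
K_\alpha=\big\{t_0\le t\le t_1,\ \ x_1\ge X(t,a\hat\xi_\alpha(\hat t),y),\ \ |x|\le(4+\alpha)d-2(t-t_0)\big\},\\
\hat\xi_\alpha(\hat t)=\frac54-\frac\alpha{40}+\frac{\hat t+1}{16}.
\end{gathered}
\]
Only $K_0$ is needed in this section.

\begin{lem}\label{ahead}
For small $\tau$ the following hold.
\begin{enumerate}
\item[(i)] If $|Z-V|\le\tau$ at a point of the lateral boundary of $K_\alpha$, then $Z$ satisfies \eqref{space} there.
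\item[(ii)] There is $\bar Z\in C([t_0,t_1];U_*+H^6(\R^n))$, with values in a fixed compact subset of $\cO$, such that $G:=\cP\bar Z$ vanishes on $K_1$ and
\[
|\nabla\bar Z|+|G|\le C/\tau,\qquad\|\bar Z-U_*\|_{H^6}+\|G\|_{H^6}\le C\tau^{-14}.
\]
For $|x|\le\delta$ we have $\bar Z(t_0)=\bar U(t_0)$ and $|\bar Z-V|\le\tau^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $\varphi_1=x_1-X(t,a\hat\xi_\alpha,y)$, the expansions \eqref{Taylor} give
\[
\partial_t\varphi_1+u\cdot\nabla\varphi_1+c|\nabla\varphi_1|=-X_t-\frac{a\mu}{16\tau}+u_1+c+O(d)=-\frac a{16}\big(\hat\xi_\alpha^2-\hat t\,\big)+o(a).
\]
This is negative, since $\hat\xi_\alpha^2-\hat t>1/2$. The spherical part of the boundary moves inwards with speed $2$, while $|u|+c=1+o(1)$ there.

(ii) Fix $\chi\in C_0^\infty(|x|<2\delta)$ with $0\le\chi\le1$ and $\chi=1$ for $|x|\le\delta$. Put
\[
V_\chi=U_*+\chi(V-U_*),\qquad G=\cP V_\chi-\chi\cR/\tilde\mu .
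\]
On $K_1$ we have $\chi=1$ and $\hat\xi>6/5$, so $G=0$ there by \eqref{res}. Also $|\nabla V_\chi|+|G|\le C/\tau$.

In the coordinates $(\xi,y)$, the Cartesian derivatives are $\tilde\mu^{-1}\partial_\xi$ and $\partial_j-(\partial_jX)\tilde\mu^{-1}\partial_\xi$. The derivatives of $\tilde\mu$ in $(\xi,y)$ of order $i\ge1$ are $O(\tau^{1-i})$. So each Cartesian derivative costs at most $C\tau^{-2}$, and
\[
\|V_\chi-U_*\|_{H^6}\le C\tau^{-12},\qquad\|G\|_{H^6}\le C\tau^{-14}.
\]
Apply Lemma \ref{pert} to $V_\chi$ and $G$, with $Z_0=V_\chi(t_0)$, $s=6$ and $\theta=1/2$. We have $\Lambda\le C$, $B\le C\tau^{-13}$ and $D\le C\tau^{19}$. This gives a solution $\bar Z$ with $\|\bar Z-V_\chi\|_{W^{1,\infty}}\le C\tau^3$, and (ii) follows.
\end{proof}

The next lemma is the main step. As in \cite{Si}, it rests on the sign of a nonlinear flux. As in \cite{LXZ}, we subtract a background state and integrate the conservation laws between moving surfaces. We choose the surfaces so as to recover the inequality behind the Hopf--Lax formula for Burgers' equation \cite{Lax57}. The weight $h$ is the one in the substitution principle of Munk--Prim \cite{MP}.

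\begin{lem}\label{lower}
There is $c_0>0$ such that the following holds for small $\tau$. Let $U$ be a $C^1$ solution on $[t_0,t_1]\times\{|x|\le4d\}$, and suppose that $|U-V|\le\tau$ at $t=t_0$ and on $K_0$. Then
\[
\sup_{t_0\le t\le t_1}\int_{|x|\le4d}\eta(U|\widehat U)\,dx\ge c_0\tau^{9/4}.
\]
\end{lem}

\begin{proof}
All $o(\cdot)$ terms below refer to $a\to0$ and are uniform in $U$.

\emph{Step 1. The Burgers profile.} Let $\hat\xi(\hat t,z)$ be the largest real root of $\frac13\hat\xi^3-\hat t\hat\xi=z$, and put
\[
w=-\hat\xi,\qquad\Phi=\tfrac12\hat t\hat\xi^2-\tfrac14\hat\xi^4 .
\]
Near $\hat t=-1$, and wherever $|\hat t|\le1$ and $\hat\xi>1$, these functions are smooth and satisfy
\begin{equation}\label{HJ}
\Phi_z=w,\qquad\Phi_{\hat t}=-\tfrac12w^2 .
\end{equation}
By \eqref{Taylor} and the assumption,
\begin{equation}\label{known}
U=U_*+awr+o(a)\qquad\text{at }t=t_0\text{ and on }K_0,\text{ for bounded }z .
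\end{equation}
Consider the line
\[
l(\hat t)=-\frac{14}3+\beta(\hat t+1),\qquad\beta=\frac{103}{48}.
\]
Its endpoints $l(-1)=-14/3$ and $l(1)=-3/8$ correspond to $\hat\xi=-2$ and $\hat\xi=3/2$. For $0\le g\le8$ set
\[
H(g)=\Phi(1,l(1)+g)-\Phi(-1,l(-1)+g)-\beta^2 .
\]
This function is bounded, and $H(0)=6-\frac9{64}-\beta^2>1$. So we can fix $\e\in(0,1)$ and a smooth function $g:\R^{n-1}\to[0,8]$, with $g=0$ for $|\hat y|\le1$ and $g=8$ for $|\hat y|\ge1+\e$, such that
\begin{equation}\label{H}
c_1:=\int_{|\hat y|\le1+\e}H(g(\hat y))\,d\hat y>0 .
\end{equation}

\emph{Step 2. The domain of integration.} Let
\[
\begin{gathered}
\Gamma_1=X(t,0,y)+a\tau\big(l(\hat t)+g(y/d)\big),\qquad\Gamma_2=X(t,0,y)+a\tau\big(l(\hat t)+8\big),\\
L=\{t_0\le t\le t_1,\ |y|\le(1+\e)d,\ \Gamma_1\le x_1\le\Gamma_2\}.
\end{gathered}
\]
The two graphs meet at $|y|=(1+\e)d$, and $|L|\le Ca\tau^2d^{n-1}$. On the graph which bounds $K_0$ we have $z<3$ at all times and $z<-1/2$ at time $t_1$, by \eqref{Taylor}. In $L$ we have $z\ge10/3$ on the face $x_1=\Gamma_2$ and $z\ge-3/8$ on the face $t=t_1$. So both faces lie in $K_0$. Thus \eqref{known} holds on every face of $L$ except $x_1=\Gamma_1$.

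The unit normal and the normal speed of this remaining face are
\[
\nu=\frac{(1,-\nabla_y\Gamma_1)}{\sqrt{1+|\nabla_y\Gamma_1|^2}},\qquad\sigma=\frac{\partial_t\Gamma_1}{\sqrt{1+|\nabla_y\Gamma_1|^2}} .
\]
Since $a\tau/d^2\to0$, they are Lipschitz functions of $(t,y)$, uniformly in $a$. Moreover,
\begin{equation}\label{normal}
\nu=e_1+O(d),\qquad\sigma=1+a\beta+O(d),\qquad\partial_t\Gamma_1=\partial_t\Gamma_2,\qquad\nabla_y(\Gamma_1-\Gamma_2)=O(a^{7/4}).
\end{equation}

\emph{Step 3. A flux which is bounded below.} Put $\kappa=1+\frac{\gamma-1}{\gamma+1}(\sigma-1)$ and
\[
\begin{aligned}
m&=\frac{\gamma+1}4\big[\rho u\cdot\nu-\sigma(\rho-1)+2\kappa(\rho h-1)\big],\\
F&=\frac{\gamma+1}4\Big[\rho(u\cdot\nu-\sigma+2\kappa h)u+\Big(p-\frac1\gamma\Big)\nu\Big].
\end{aligned}
\]
If $\nu$ and $\sigma$ were constant, \eqref{sys} would give $\partial_tm+\dv F=0$. So only derivatives of $\nu$ and $\sigma$ contribute, and \eqref{rel} yields
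\begin{equation}\label{err}
|\partial_tm+\dv F|\le C\big(1+\eta(U|\widehat U)\big).
\end{equation}
Let $\psi(\varpi)=\varpi^\gamma/\gamma-\kappa^2\varpi$ for $\varpi>0$. Using $\rho h^2=\varpi$ and completing the square, we obtain
\begin{equation}\label{square}
F\cdot\nu-\sigma m=Q(U)-Q(U_*),
\end{equation}
where
\[
Q(U)=\frac{\gamma+1}4\big[\rho(u\cdot\nu-\sigma+\kappa h)^2+\psi(\varpi)-\min\psi\big]\ge0\qquad\text{for all }U\in\cO .
\]
The minimum of $\psi$ is attained at $\varpi_\kappa=\kappa^{2/(\gamma-1)}$, and $\psi''(\varpi_\kappa)=\gamma-1+o(1)$. For a state $U=U_*+awr+o(a)$ we have $h=1+o(a)$, and both $u\cdot\nu-\sigma+\kappa h$ and $\varpi-\varpi_\kappa$ equal $\frac2{\gamma+1}a(w-\beta)+o(a)$. For such a state, therefore,
\begin{equation}\label{exp}
m=aw+o(a),\qquad F=O(a),\qquad Q(U)=\tfrac12a^2(w-\beta)^2+o(a^2).
\end{equation}
In particular, $Q(U_*)=\frac12a^2\beta^2+o(a^2)$.

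\emph{Step 4. Integration.} Let $I(t)$ be the integral of $m$ over the time slice of $L$, and let
\[
\mathcal F_i=\big(F\cdot(1,-\nabla_y\Gamma_i)-m\,\partial_t\Gamma_i\big)\big|_{x_1=\Gamma_i},\qquad i=1,2 .
\]
By the divergence theorem,
\begin{equation}\label{div}
I(t_1)-I(t_0)=\int_{t_0}^{t_1}\!\!\int_{|y|\le(1+\e)d}(\mathcal F_1-\mathcal F_2)\,dy\,dt+\iint_L(\partial_tm+\dv F)\,dx\,dt .
\end{equation}
Whatever the values of $U$ on $x_1=\Gamma_1$ may be, \eqref{square} gives
\[
\mathcal F_1\ge-\tfrac12a^2\beta^2-o(a^2).
\]
On the other faces we use \eqref{HJ}, \eqref{known}, \eqref{normal} and \eqref{exp}. They give
\[
-\mathcal F_2=a^2\Big(\beta w-\frac12w^2\Big)+o(a^2)=a^2\frac d{d\hat t}\Phi\big(\hat t,l(\hat t)+8\big)+o(a^2)
\]
and
\[
\frac{I(T\pm\tau)}{a^2\tau d^{n-1}}=\int_{|\hat y|\le1+\e}\Big[\Phi\big(\pm1,l(\pm1)+8\big)-\Phi\big(\pm1,l(\pm1)+g(\hat y)\big)\Big]d\hat y+o(1).
\]
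Insert these in \eqref{div}. The terms containing $l+8$ cancel, and by \eqref{H} we are left with
\[
-\iint_L(\partial_tm+\dv F)\,dx\,dt\ge\big(c_1-o(1)\big)a^2\tau d^{n-1}.
\]
Since $|L|=o(a^2\tau d^{n-1})$, it follows from \eqref{err} that
\[
\sup_{t_0\le t\le t_1}\int_{|x|\le4d}\eta(U|\widehat U)\,dx\ge C^{-1}a^2d^{n-1}\ge C^{-1}a^{9/2}.
\]
The last inequality uses $n\le3$. As $\tau=ba^2$, the lemma is proved.
\end{proof}

We can now combine these lemmas.

\begin{proof}[Proof of Theorem \ref{thm1}]
The case $U_0=\bar U_0$ is clear. Otherwise define $\tau$ by $\|U_0-\bar U_0\|_{L^2}=\tau^M$, with $M$ to be chosen. Fix $\theta\in(0,1)$ with $(1-\theta)s>n/2+1$. Below, the exponents $C$ depend only on $\bar U$ and $s$, and $\tau$ is small in terms of $R$ as well.

First apply Lemma \ref{pert} on $[0,t_0]\times\Omega$, with $\bar U$ in place of $V$ and with $G=0$. By \eqref{typeI} we have $\Lambda,B\le\tau^{-C}$. So for large $M$ the solution $U$ exists on $[0,t_0]$, which means that $T(U_0)>T-\tau$. At time $t_0$ it satisfies
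\begin{equation}\label{t0}
\|U-\bar U\|_{L^2}\le\tau^{M-C},\qquad\|U-\bar U\|_{H^s}\le\tau^{-C},\qquad\|U-\bar U\|_{L^2\cap L^\infty}\le\tau^2 .
\end{equation}

Next apply Lemma \ref{pert} on $[t_0,t_1]\times\R^n$, to the functions $\bar Z$ and $G$ of Lemma \ref{ahead} and the data
\[
Z_0=\bar Z(t_0)+\chi\,(U-\bar U)(t_0).
\]
Now $\Lambda\le C$, $B\le\tau^{-C}$ and $D\le\tau^{M-C}$. For large $M$ we get a solution of $\cP Z=G$ with $|Z-\bar Z|\le\tau^2$. Thus $Z$ solves \eqref{sys} on $K_0$, and it satisfies $|Z-V|\le\tau$ and $Z(t_0)=U(t_0)$ there.

Suppose that $T(U_0)>t_1$. Lemma \ref{uniq} and Lemma \ref{ahead}(i) give $U=Z$ on $K_0$. Together with \eqref{t0}, this allows us to apply both Lemma \ref{upper} and Lemma \ref{lower}, and we get
\[
c_0\tau^{9/4}\le C\tau^{5/2}.
\]
This is false for small $\tau$. Hence $T-\tau<T(U_0)\le T+\tau$. This proves \eqref{lifespan}; the constants produced by the normalization of $U_*$ are absorbed by increasing $M$.
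\end{proof}

\section{Proof of Theorem \ref{thm2}: Irrotational Flows}\label{sec4}

Lemmas \ref{upper} and \ref{lower} involve no bound on the derivatives of $U$. So we only have to replace Lemma \ref{pert}. For potential flows, $(\rho,u)$ solves a system of wave equations whose metric depends on $(\rho,u)$ and whose right-hand side is quadratic in the first derivatives. The theorem of Smith--Tataru \cite{ST} (see also \cite[Section 1.2]{AIT}), combined with the classical continuation criterion, gives the following.

\medskip
\noindent\textbf{(ST)} \emph{Let $s_n<s'\le3$ and $R'>0$, and let $\mathcal K\subset\cO$ be compact. There is $\delta_0>0$ such that all $\mathcal K$-valued potential data $U_0\in U_\infty+H^3$ with $\|U_0-U_\infty\|_{H^{s'}}\le R'$ have $T(U_0)>\delta_0$. On $[0,\delta_0]$ these solutions stay in a fixed compact subset of $\cO$, and $\int_0^{\delta_0}\|\nabla U\|_{L^\infty}dt\le1$.}
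\medskip

The result is proved on $\R^n$. It carries over to $\Omega$ by finite speed of propagation, after cutting off the density and a local velocity potential in small balls.

Fix $s_n<s'<s\le3$. We write $Y^k\rightsquigarrow Y$ if $Y^k-Y$ is bounded in $H^s$ and tends to zero in $L^2$. By interpolation this implies convergence in $H^{s'}$, and hence uniform convergence, because $s'>n/2$.

\begin{lem}\label{short}
Let $\mathcal Y$ be a bounded set of potential data in $U_\infty+H^3$, with values in a fixed compact subset of $\cO$. There is $\delta_0>0$ with the following property. If potential data $Y^k\in U_\infty+H^3$ satisfy $Y^k\rightsquigarrow Y\in\mathcal Y$, then for large $k$ the corresponding solutions exist on $[0,\delta_0]$, and $Y^k(t)\rightsquigarrow Y(t)$ uniformly on this interval.
\end{lem}

\begin{proof}
For large $k$, (ST) applies to $Y$ and $Y^k$ with $R'$ and $\mathcal K$ depending only on $\mathcal Y$. The bound for $\int\|\nabla Y^k\|_{L^\infty}dt$ and \eqref{KP} propagate the $H^s$ bound. The $L^2$ estimate for $Y^k-Y$ propagates the convergence.
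\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(i) Fix a small $\tau$ and keep the notation and normalization of Section \ref{sec3}. Apply Lemma \ref{short} finitely many times, with $\mathcal Y=\{\bar U(t):0\le t\le t_0\}$. This shows that $T(U_0^k)>t_0$ for large $k$, and that
\begin{equation}\label{conv}
U^k(t_0)\rightsquigarrow\bar U(t_0).
\end{equation}
Suppose that $T(U_0^k)>t_1$ along a subsequence. We claim that $U^k\to\bar Z$ uniformly on $K_0$.

By Lemma \ref{ahead}(i), the particle paths of $\bar Z$ stay in $K_1$ when they are followed backwards to time $t_0$. Hence $\bar Z$ is isentropic and irrotational on $K_1$. The time slices $K_\alpha(t)$ are homeomorphic to half balls. So the velocity of $\bar Z$ on $K_1(t)$ is a gradient $\nabla\bar\phi$, where we take $\bar\phi$ with mean zero. Let $\bar\rho$ be the density of $\bar Z$.

Choose a smooth cutoff $0\le\chi_*(t,x)\le1$ which equals $1$ on $K_{1/2}$ and vanishes outside $K_{3/4}$. Let $Y_t$ be the potential datum on $\R^n$ with density $1+\chi_*(\bar\rho-1)$ and velocity $\nabla(\chi_*\bar\phi)$, both taken at time $t$. Lemma \ref{short}, with $U_*$ as the constant state, applies to $\mathcal Y=\{Y_t:t_0\le t\le t_1\}$ and gives a number $\delta_0$. Take a partition $t_0=T_0<\dots<T_N=t_1$ with steps at most $\delta_0$, and put $\alpha_j=2^{-j-1}$. We prove by induction that
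\begin{equation}\label{ind}
U^k(T_j)\rightsquigarrow\bar Z(T_j)\quad\text{locally in the interior of }K_{\alpha_j}(T_j).
\end{equation}
For $j=0$ this follows from \eqref{conv}.

Assume \eqref{ind} for some $j<N$. On $K_{\alpha_j}(T_j)$ write $u^k-\nabla\bar\phi=\nabla\phi^k$, where $\phi^k$ has mean zero on a fixed interior ball. Then $\phi^k$ is bounded in $H^{s+1}_{\rm loc}$ and tends to zero in $H^1_{\rm loc}$. Choose a cutoff $\chi_j$ which is supported in the interior of $K_{\alpha_j}(T_j)$ and equals $1$ on $K_{\alpha_{j+1}}(T_j)$. Add $\chi_j(\rho^k-\bar\rho)$ to the density of $Y_{T_j}$, and add $\nabla(\chi_j\phi^k)$ to its velocity. We obtain potential data $Y^k\rightsquigarrow Y_{T_j}$ in $U_*+H^3$, which equal $U^k(T_j)$ on $K_{\alpha_{j+1}}(T_j)$.

Let $Y^k(t)$ and $Y(t)$ be the solutions with data $Y^k$ and $Y_{T_j}$ at time $T_j$. By Lemma \ref{short}, $Y^k(t)\rightsquigarrow Y(t)$ uniformly on $[T_j,T_{j+1}]$. On the region $K_{\alpha_{j+1}}\cap\{T_j\le t\le T_{j+1}\}$, Lemma \ref{uniq} and Lemma \ref{ahead}(i) give $Y=\bar Z$. Hence $|Y^k-V|\le\tau$ on this region for large $k$, and the same two lemmas give $U^k=Y^k$ there. This proves \eqref{ind} for $j+1$, together with the uniform convergence on this region. The claim follows.

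By the claim and \eqref{conv}, Lemmas \ref{upper} and \ref{lower} both apply to $U^k$ for large $k$. Their constants do not depend on $\tau$, so they contradict each other if $\tau$ was chosen small. Hence $T-\tau<T(U_0^k)\le T+\tau$ for large $k$, and (i) follows.

(ii) We first make the data constant near a point, which we take as the origin. Let $\chi_0$ be a cutoff which equals $1$ on the unit ball, and let $\phi$ be a local velocity potential of $\bar U_0$. Subtract
\[
\chi_0(x/\e)\big(\rho-\rho(0)\big)\qquad\text{and}\qquad\nabla\big[\chi_0(x/\e)\big(\phi-\phi(0)-x\cdot\nabla\phi(0)\big)\big]
\]
from the density and the velocity. As $\e\to0$, these terms are bounded in $H^2$ and tend to zero in $L^2\cap L^\infty$. So they tend to zero in $H^s$, since $s<2$. We may therefore assume that the data are constant near the origin, and we normalize this constant state to $U_*$.

Fix a small $\delta_1>0$ and a function $\varphi\in C_0^\infty(-1,1)$ with $\min\varphi''=-2/(\gamma+1)$. For a small parameter $\lambda>0$, consider the simple plane wave with data
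\[
u_1=\lambda\varphi'\Big(\frac{x_1}{\delta_1\lambda}\Big),\qquad c=1+\frac{\gamma-1}2u_1 .
\]
Its gradient blows up at time $\delta_1$, on a plane $x_1=\delta_1+O(\delta_1\lambda)$. For a large constant $C_1$, the truncated cone
\[
|x-\delta_1e_1|\le(1+C_1\lambda)(\delta_1-t)+C_1\delta_1\lambda,\qquad0\le t<\delta_1,
\]
satisfies \eqref{space} for this wave, and the gradient is unbounded in it. The base of the cone meets the slab $|x_1|\le\delta_1\lambda$ only where $|y|\le C_2\delta_1\sqrt\lambda$.

Multiply the density perturbation and the potential $\delta_1\lambda^2\varphi(x_1/(\delta_1\lambda))$ of this wave by $\chi_0\big((0,y)/(C_2\delta_1\sqrt\lambda)\big)$, and add the resulting perturbation to the data. The new data are potential, and they agree with the plane wave on the base of the cone. By Lemma \ref{uniq}, their lifespan is at most $\delta_1$. The $H^s$ norm of the added perturbation is at most
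\[
C(\delta_1)\,\lambda\cdot\lambda^{1/2-s}\cdot\lambda^{(n-1)/4}=C(\delta_1)\,\lambda^{s_n-s}.
\]
Choosing first $\e$, then $\delta_1$, and then $\lambda$ small, we obtain the required sequence.
\end{proof}

\end{document}
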